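\documentclass[a4paper,10pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,booktabs}
\usepackage[a4paper]{geometry}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\bff}{\mathbf f}
\newcommand{\bk}{\mathbf k}
\newcommand{\bb}{\mathbf b}
\newcommand{\cV}{\mathcal V}
\newcommand{\cC}{\mathcal C}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cR}{\mathcal R}
\newcommand{\cX}{\mathcal X}
\newcommand{\eps}{\varepsilon}
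\newcommand{\dd}{\,\mathrm d}
\DeclareMathOperator{\Div}{div}
\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\dist}{dist}

\title[Brownian spheres in a Stokes fluid]{Absence of contact and mean-field limit
for Brownian spheres in a Stokes fluid}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The standard model of a colloidal suspension is a diffusion process for $N$ rigid
spheres, whose mobility matrix is obtained by solving the Stokes equations around
all of them. This matrix is not a sum of pair interactions, and it degenerates when
two spheres are about to touch. Derivations of macroscopic equations for suspensions
usually avoid this difficulty by keeping the particles apart, which cannot be done
once they perform Brownian motion.

\smallskip

We prove that the spheres almost surely never touch, so that the model is globally
well posed without reflection and without a repulsive potential. We then establish
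its mean-field limit in three dimensions, in the critical regime where the radius is
of order $1/N$. The limit is a Smoluchowski equation coupled to the Stokes system.
Convergence holds in relative entropy per particle, at an algebraic rate, on every
bounded time interval. Sedimentation under gravity is included, and no lower bound
on the initial distances is needed.

\smallskip

The first proof adapts the entropy test by which Gess, Gvalani, Kunick and Otto
excluded touch-down for a discretized thin film with thermal noise. The second uses
the relative entropy method, and
no derivative of the mobility is ever estimated. The main new ingredient is an
inequality that bounds the probability of clusters by the degenerate entropy
dissipation.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

The particles of a colloidal suspension are so small that their inertia, and that of
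the surrounding fluid, can be neglected, while thermal fluctuations cannot. For $N$
rigid spheres of radius $R$ with centers $q=(x_1,\dots,x_N)$, the accepted model
\cite{Batchelor,EM,BB} is the stochastic differential equation (SDE)
\begin{equation}\label{sde}
 \mathrm dq_t=\big(M\bff+\theta\Div M\big)(q_t)\dd t+\sqrt{2\theta M(q_t)}\dd\beta_t .
\end{equation}
Here $\bff$ is the vector of external forces, $\theta$ is the temperature, and
$\beta$ is a Brownian motion in $\R^{3N}$. The mobility matrix $M(q)$ turns forces
into velocities. To evaluate it, one has to solve the Stokes equations in the
complement of all the spheres, with the no-slip boundary condition.

\medskip

In this paper we derive a macroscopic equation from \eqref{sde}. We work in the regime
\begin{equation}\label{scaling}
 R=\frac1{6\pi\gamma N},\qquad \theta=\frac\tau N,\qquad
 \bff(q)=\frac1N\big(f(x_1),\dots,f(x_N)\big),
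\end{equation}
with fixed $\gamma,\tau>0$ and a fixed force field $f$, for instance gravity. In this
regime the drift of a single particle through the fluid, its diffusion, and the flow
generated by all other particles are of the same order. The expected limit for the
particle density $\rho$ is the Smoluchowski--Stokes system
\begin{equation}\label{limit}
 \partial_t\rho+\Div\big(\rho(u+\gamma f)\big)=\gamma\tau\Delta\rho,\qquad
 -\Delta u+\nabla p=\rho f,\qquad \Div u=0\qquad\text{in }\R^3 .
\end{equation}

\medskip

The obstacle is the boundary of the configuration space, where spheres touch. Without
noise, the limit is obtained by showing that well separated particles remain well
separated, so that $M$ can be expanded into pair interactions. With noise this
strategy is not available. A Brownian sphere sweeps a volume of order $R$ per unit
time, so under \eqref{scaling} one expects each particle to come within a few radii
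of another one at a rate of order one. During such an encounter the expansion of $M$
breaks down, $M$ degenerates because of lubrication, and there is no useful pointwise
bound on the It\^o term $\theta\Div M$. It is not even clear a priori that
\eqref{sde} has global solutions.

\medskip

We settle both questions. Theorem~\ref{thm:contact} states that for every $N$ and
every initial configuration, the spheres almost surely never touch.
Theorem~\ref{thm:main} states that the law $F_t$ of $q_t$ satisfies
\[
 \sup_{t\le T}\frac1N H\big(F_t\,|\,\rho_t^{\otimes N}\big)
 \le C_T\Big(\frac1N H\big(F_0\,|\,\rho_0^{\otimes N}\big)+N^{-1/15}\Big)
\]
for every $T<\infty$, where $H$ is the relative entropy and $\rho$ solves
\eqref{limit}. This applies in particular to independent initial positions
conditioned on not overlapping (cf.\ Corollary~\ref{cor:chaos}). To our knowledge, it
is the first mean-field limit for moving Brownian particles with the exact
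hydrodynamic interaction. We do not treat the regime $NR\to\infty$, and the exponent
$1/15$ is not expected to be optimal.

\medskip

The idea for excluding contact comes from work of Gess, Gvalani, Kunick and Otto on the thin-film
equation \cite[Sections 6--8]{GGKO}. They consider a diffusion of the same form as
\eqref{sde} on a simplex, with a mobility that degenerates at the boundary. Following
\cite{BF,GR}, they use an entropy whose gradient is mapped by the mobility to an
explicit vector field. The It\^o term in the entropy balance is then the divergence of
that field, and the balance serves as a Feller test in high dimension. We use this idea
in Section~\ref{sec:contact}, where the entropy is the logarithm of the inverse gaps,
and the Feller test excludes contact. In Section~\ref{sec:entropy}, we use the relative
entropy method, whose balance has a similar structure: the entropy is
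taken relative to $\rho_t^{\otimes N}$, and the explicit vector field is the velocity
of the limit equation. The chain rule now holds only up to an error. We measure this
error in the dissipation metric, where it can be estimated by comparison fields.

\medskip

The error involves the Coulomb energy of the configuration, because a cluster of
particles moves faster than a single one. Relative entropy does not control this
energy: confining a fraction $\eps$ of the particles to a ball of radius $r$ costs
about $\eps\log\frac1r$ per particle, but produces the energy $\eps^2/r$. The entropy
dissipation has to be used instead, although it degenerates precisely in dense
clusters, where a particle may be caged by its neighbors. In
Section~\ref{sec:clusters} we overcome this by scanning the configuration from the top
down, until it first becomes crowded. The particles met up to then suffice to detect
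the cluster, and a fixed proportion of them can escape upwards.

\section{State of the art}

For particles without inertia and without noise, Jabin and Otto \cite{JO} showed that
a well separated cloud settles like a collection of isolated spheres if $NR$ is small.
This identifies \eqref{scaling} as the critical regime. The system \eqref{limit} with
$\tau=0$ was derived by H\"ofer \cite{Hoefer} for minimal distances of order
$N^{-1/3}$, and by Mecherbet \cite{Mecherbet} for $R\sim1/N$ under weaker separation
hypotheses. H\"ofer and Schubert \cite{HS} included Einstein's correction to the
viscosity, and Duerinckx \cite{Duerinckx} treated non-spherical particles. These are
the closest predecessors of Theorem~\ref{thm:main}. All of them propagate a lower bound
on the distances between the particles.

\medskip

Much less is known with noise. H\"ofer, Leocata and Mecherbet \cite{HLM} derive the
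elastic stress generated by Brownian particles in a model where these rotate about
fixed centers. In the physics literature, equations for the density are obtained from
\eqref{sde} by keeping only two-body terms of $M$ and closing the resulting hierarchy,
see for example \cite{RL}. Brownian hard spheres without hydrodynamic interaction do
collide, and are defined by reflection \cite{ST}.

\medskip

That viscosity prevents contact has been proved in several deterministic settings: for
a body near a wall \cite{Hillairet,HT}, for finitely many spheres in a Stokes fluid
\cite{HSa}, and for a beam above a fluid layer \cite{GH,Liu}. With noise, the vanishing
of the relative mobility of two spheres at contact is classical in physics
\cite{Batchelor}. We are not aware of a proof of Theorem~\ref{thm:contact} for general
$N$. Our proof combines an inequality of Starovoitov \cite{Starovoitov} with the
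standard cut-off criterion for Dirichlet forms \cite[Section 1.6]{FOT}. For Dirichlet
forms in the context of thin films, see \cite{GOS}.

\medskip

The relative entropy method is due to Yau \cite{Yau}, and was developed for singular
pair interactions by Jabin and Wang \cite{JW}. The use of Fisher information to control
close encounters goes back at least to Fournier, Hauray and Mischler \cite{FHM}. In
\cite{JW,FHM} the diffusion matrix is constant. Ordering hard spheres along a
coordinate in order to move them apart is a device also found in \cite{DLM}.

\section{The suspension as a gradient flow}\label{sec:gf}

Fix $N\ge2$ and $R>0$. The configuration space is
\[
 Q:=\big\{q\in\R^{3N}:\ h_{ij}:=|x_i-x_j|-2R>0\ \text{ for all }i\ne j\big\},
\]
and we write $B_i:=B(x_i,R)$. Let $\dot H^1$ be the completion of
$C_c^\infty(\R^3;\R^3)$ in the norm $\|\nabla v\|_{L^2}$. Let $\cV_q$ be the closed
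subspace of those $v\in\dot H^1$ that are divergence free and rigid on every ball,
\[
 v(x)=U_i+\Omega_i\times(x-x_i)\qquad\text{for }x\in B_i ,
\]
and put $U(v):=(U_1,\dots,U_N)$. We normalize the viscosity to one. The field $v$ then
dissipates energy at the rate $\int|\nabla v|^2$, which gives the metric
tensor\footnote{Minimizing over the angular velocities makes the spheres torque free.
Their orientations do not influence the motion of the centers, so we ignore them.}
\begin{equation}\label{metric}
 |U|_g^2:=\inf\Big\{\int_{\R^3}|\nabla v|^2:\ v\in\cV_q,\ U(v)=U\Big\}.
\end{equation}
This quadratic form is finite by Appendix~\ref{app:field}, and it is positive definite
because $v\mapsto U(v)$ is continuous. The mobility $M(q)$ is its inverse. Thus, for
$\xi\in\R^{3N}$,
\begin{equation}\label{dual}
 |\xi|_M:=(\xi\cdot M\xi)^{1/2}
 =\sup\big\{\xi\cdot U(v):\ v\in\cV_q,\ \|\nabla v\|_{L^2}\le1\big\}.
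\end{equation}
The Stokes flow generated by the forces $\xi$ is the unique $u_\xi\in\cV_q$ with
\begin{equation}\label{flow}
 \int\nabla u_\xi:\nabla v=\xi\cdot U(v)\quad\text{for all }v\in\cV_q ,
 \qquad\text{and}\qquad U(u_\xi)=M\xi .
\end{equation}
If $\bff=-\nabla E$, the noiseless motion $\dot q=M\bff$ is therefore the gradient flow
of $E$ with respect to \eqref{metric}.

\medskip

The map $M$ is smooth on $Q$. Indeed, given $q^0\in Q$, choose cut-off functions
$\eta_i$ with disjoint supports, equal to one near the balls of $q^0$. For $q$ near
$q^0$, the time-one map of $\sum_i\curl\big(\frac12\eta_i(x)(x_i-x_i^0)\times x\big)$
preserves volume and translates these balls onto those of $q$. The push-forward
identifies $\cV_{q^0}$ with $\cV_q$ and preserves $U$. It turns \eqref{flow} into a
coercive problem on a fixed space, with coefficients that depend smoothly on $q$.

\section{Thermal fluctuations and the mean-field scaling}\label{sec:thermal}

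As in \cite[Section 4]{GGKO}, the noise is determined by the gradient flow structure.
One requires the Gibbs measure $\nu=e^{-E/\theta}$ to be reversible, with Dirichlet form
$\theta\int|\nabla\phi|_M^2\,\nu$. The density $F$ of the process then solves
\begin{equation}\label{fp}
 \partial_tF=\Div\big(M(\theta\nabla F-F\bff)\big),
\end{equation}
and \eqref{sde} is the corresponding It\^o equation. We use \eqref{sde} and \eqref{fp}
also for forces that are not gradients.

\medskip

Let $\Phi(x):=\frac1{8\pi}\big(\frac{\mathrm{Id}}{|x|}+\frac{x\otimes x}{|x|^3}\big)$ be
the Oseen tensor, so that $u=\Phi*(\rho f)$ in \eqref{limit}. For distant spheres,
$M_{ii}\approx\frac1{6\pi R}\mathrm{Id}$ and $M_{ij}\approx\Phi(x_i-x_j)$. Under
\eqref{scaling} this suggests the following correspondence.
\begin{center}
\begin{tabular}{c|c}
 particles & limit\\ \midrule
 $\frac1NM_{ii}f(x_i)$ & $\gamma f(x_i)$\\[1ex]
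 $\frac1N\sum_{j\ne i}M_{ij}f(x_j)$ & $u(x_i)$\\[1ex]
 $\theta M_{ii}$ & $\gamma\tau\,\mathrm{Id}$
\end{tabular}
\end{center}

\begin{assumption}\label{ass}
The field $f:\R^3\to\R^3$ is smooth and bounded together with all its derivatives. The
function $\rho_0$ is a smooth positive probability density on $\R^3$, and
$|\nabla^m\rho_0|\le C_m\rho_0$ for every $m$.
\end{assumption}

Examples are $f=-e_3$ and $\rho_0\propto\exp(-\sqrt{1+|x|^2})$. By
Appendix~\ref{app:pde}, the system \eqref{limit} then has a global solution $\rho$ with
the same properties as $\rho_0$, uniformly on bounded time intervals. We set
\begin{equation}\label{kb}
 k:=f-\tau\nabla\log\rho,\qquad b:=u+\gamma k .
\end{equation}
On bounded time intervals, $\rho$, $\nabla\log\rho$, $\partial_t\log\rho$, $k$, $b$ and
$\nabla b$ are bounded. Since $\Phi*\nabla\rho=0$, the system \eqref{limit} can be
written as
\begin{equation}\label{limit2}
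 \partial_t\rho+\Div(\rho b)=0,\qquad u=\Phi*(\rho k).
\end{equation}

\section{Bounds on the mobility}\label{sec:mob}

The degeneracy of $M$ is described by the weights
\[
 w_i(q):=\min\Big\{1,\ \min_{j\ne i}\frac{h_{ij}}R\Big\}.
\]
We denote by $\sigma_i$ the uniform probability measure on $\partial B_i$.

\begin{lem}\label{lem:mob}
There is a universal constant $C$ such that, for all $q\in Q$ and $\xi,U\in\R^{3N}$,
\begin{align}
 |\xi|_M^2&\le\frac1R\sum_i|\xi_i|^2+\sum_{i\ne j}\frac{|\xi_i||\xi_j|}{|x_i-x_j|},
 \label{upper}\\
 |U|_g^2&\le CR\sum_i\frac{|U_i|^2}{w_i}\qquad\text{and}\qquad
 |\xi|_M^2\ge\frac1{CR}\sum_iw_i|\xi_i|^2,\label{lower}\\
 |\nabla h_{ij}|_M^2&\le\frac{Ch_{ij}}{R^2}\qquad\text{if }h_{ij}\le R.\label{lub}
\end{align}
\end{lem}

\begin{proof}
For $v\in\cV_q$ we have $U_i=\int v\dd\sigma_i$. By \eqref{dual}, $|\xi|_M$ is at most
the $\dot H^{-1}$ norm of $\sum_i\xi_i\sigma_i$. Newton's theorem now gives
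\eqref{upper}.

\smallskip

In Appendix~\ref{app:field} we construct, for each $i$, a divergence-free field $v_i$
supported in $B(x_i,2R)$. It equals $U_i$ on $B_i$, vanishes on the other balls, and
satisfies $\int|\nabla v_i|^2\le CR|U_i|^2/w_i$. The balls $B(x_i,2R)$ have bounded
overlap, so $\sum_iv_i$ proves the first inequality in \eqref{lower}. The second one is
its dual.

\smallskip

For \eqref{lub} we follow \cite{Starovoitov}. Let $h=h_{ij}\le R$ and $v\in\cV_q$. Let
$\Gamma_r$ be the part of the gap between $B_i$ and $B_j$ within distance $r$ of the line
through the centers. For $r\le r_0:=\frac12\sqrt{Rh}$, its thickness is at most $2h$.
Subtract from $v$ the rigid motion of $B_i$ and call the result $v'$. Since
$R^3|\Omega_i|^2\le C\int_{B_i}|\nabla v|^2$, we have
$\|\nabla v'\|_{L^2(\Gamma_{r_0})}\le C\|\nabla v\|_{L^2}$. The flux of $v'$ through
$\partial\Gamma_r\cap\partial B_i$ vanishes. Its flux through
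$\partial\Gamma_r\cap\partial B_j$ has modulus $\pi r^2|\nabla h_{ij}\cdot U(v)|$,
because rotations do not contribute. By incompressibility, the latter flux passes through
the lateral boundary of $\Gamma_r$. We integrate over $r\in(0,r_0)$ and use Poincar\'e's
inequality across the gap to get
\[
 r_0^3\,|\nabla h_{ij}\cdot U(v)|\le C\int_{\Gamma_{r_0}}|v'|
 \le C(r_0^2h)^{1/2}\,h\,\|\nabla v\|_{L^2}.
\]
In view of \eqref{dual}, this is \eqref{lub}.
\end{proof}

\section{Absence of contact}\label{sec:contact}

By \eqref{lub}, the mobility of a gap $h$ is at most proportional to $h$. The function
whose derivative is turned into a constant by such a mobility is $\log\frac1h$. We
therefore base the Feller test on the entropy
\[
 S(q):=\sum_{i<j}\log_+\frac R{h_{ij}} .
\]

\begin{thm}\label{thm:contact}
Let $N\ge2$ and $R,\theta>0$, and let $\bff:Q\to\R^{3N}$ be bounded and locally
Lipschitz. For every $q_0\in Q$, the equation \eqref{sde} has a unique strong solution,
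and almost surely this solution is defined and stays in $Q$ for all $t\ge0$.
\end{thm}

\begin{proof}
In this proof, constants may depend on $N$, $R$ and $\theta$. The coefficients of
\eqref{sde} are locally Lipschitz in $Q$. Hence there is a unique strong solution up to
the time $t_*$ at which it leaves every compact subset of $Q$. By \eqref{upper}, the
matrix $M$ is bounded.

\smallskip

Consider first the force $\bar\bff:=\theta\nabla\log\nu$, where
$\nu:=\exp(-\sum_i\sqrt{1+|x_i|^2})$. The generator is then
$L=\theta\nu^{-1}\Div(\nu M\nabla\,\cdot\,)$. Let $\phi(q):=\E_q[e^{-t_*}]$. Exhaust $Q$
by smooth bounded open sets $Q_n\Subset Q$. Then $\phi$ is the decreasing limit of the
solutions of $L\phi_n=\phi_n$ in $Q_n$ with $\phi_n=1$ on $\partial Q_n$. By interior
regularity, $\phi$ is smooth and $L\phi=\phi$ in $Q$. Testing with $\chi^2\phi\nu$ and
using $0\le\phi\le1$, we find
\begin{equation}\label{cacc}
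 \int_Q\chi^2\phi^2\nu\le\theta\int_Q|\nabla\chi|_M^2\,\nu
\end{equation}
for every Lipschitz function $\chi$ with compact support in $Q$. We choose
$\chi_n:=\big(1-\frac{S+|q|}n\big)_+$. On its support, $h_{ij}\ge Re^{-n}$ for all
$i\neq j$. Hence \eqref{lub} yields
\[
 \int_Q|\nabla\chi_n|_M^2\,\nu
 \le\frac C{n^2}\Big(1+\int_{Re^{-n}}^R\frac{\mathrm dh}h\Big)\le\frac Cn .
\]
Since $\chi_n\uparrow1$, the inequality \eqref{cacc} shows that $\phi\equiv0$. Thus
$t_*=\infty$ almost surely, for every starting point.

\smallskip

For a general force, the drift differs from the previous one by $M(\bff-\bar\bff)$, and
$|\bff-\bar\bff|_M$ is bounded. Girsanov's theorem provides a weak solution that stays in
$Q$ on any given bounded time interval. Uniqueness up to $t_*$ concludes the proof.
\end{proof}

\begin{rem}
The test is borderline. A single gap with mobility $ch$ would solve
$\mathrm dh=c\theta\dd t+\sqrt{2c\theta h}\dd\beta$. Up to a constant factor this is a
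squared Bessel process of dimension two, which avoids zero but comes arbitrarily close to
it. This is why we do not attempt to bound the minimal distance in what follows.
\end{rem}

\section{The relative entropy balance}\label{sec:entropy}

From now on we assume \eqref{scaling} and Assumption~\ref{ass}, we fix $T<\infty$, and we
take $N$ large. The symbol $\lesssim$ stands for $\le C$, and the constants $c,C>0$ depend
only on $T$, $\gamma$, $\tau$, $f$ and $\rho_0$. Let $G_t:=\rho_t^{\otimes N}$. Let $q_0$
be independent of $\beta$, with a density $F_0$ on $Q$ such that
$H(F_0|G_0):=\int F_0\log\frac{F_0}{G_0}$ is finite. Densities on $Q$ are extended by zero
to $\R^{3N}$. We write $F_t$ for the density of $q_t$, and $\E$ and $\Prob$ for expectation
and probability under $F_t$. We introduce
\[
 \xi:=\nabla\log\frac FG,\qquad
 \bk:=\bff-\theta\nabla\log G=\frac1N\big(k(x_1),\dots,k(x_N)\big),
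\]
and the entropy and its degenerate dissipation per particle,
\[
 \cH:=\frac1NH(F|G),\qquad I:=\frac1N\sum_i\E\big[w_i|\xi_i|^2\big].
\]

\begin{lem}\label{lem:balance}
The density $F_t$ exists, $\sqrt{F_t}\in H^1_{\rm loc}(Q)$ for almost every $t$, and
$\int_0^T\E|\xi|_M^2\dd t<\infty$. For all $t\le T$,
\begin{equation}\label{balance}
 H(F_t|G_t)+\theta\int_0^t\E|\xi|_M^2\dd s
 \le H(F_0|G_0)+\int_0^t\E\big[\xi\cdot M\bk-\partial_t\log G\big]\dd s .
\end{equation}
\end{lem}

\begin{proof}
Let $Q_n$ be an exhaustion as above. Choose smooth positive probability densities $F_0^n$
on $\overline{Q_n}$ with $F^n_0\to F_0$ in $L^1$ and $H(F_0^n|G_0)\to H(F_0|G_0)$. Let
$F^n$ solve \eqref{fp} in $Q_n$ with zero flux through $\partial Q_n$. It is positive, it
is smooth for $t>0$, and $\partial_tF^n=\Div(F^nM(\theta\xi^n-\bk))$. Thus $F^n$ satisfies
\eqref{balance} with equality. For fixed $N$, the quantities $|\bk|_M$ and
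$\partial_t\log G$ are bounded. By Young's inequality,
\[
 M^{1/2}\sqrt{F^n}\,\xi^n=M^{1/2}\big(2\nabla\sqrt{F^n}-\sqrt{F^n}\,\nabla\log G\big)
\]
is therefore bounded in $L^2((0,T)\times Q)$, after extension by zero.

The density $F^n_t$ is the law of the diffusion with conormal reflection on
$\partial Q_n$, which solves \eqref{sde} until it reaches $\partial Q_n$. By
Theorem~\ref{thm:contact}, $F_t^n$ converges in total variation to the law of $q_t$,
uniformly for $t\le T$. Hence $F_t$ exists and $\sqrt{F^n}\to\sqrt F$ in $L^2$. It follows
that $M^{1/2}\sqrt{F^n}\xi^n$ converges weakly to $M^{1/2}\sqrt F\xi$, and that
$M^{1/2}\sqrt{F^n}\bk$ converges strongly to $M^{1/2}\sqrt F\bk$. So the right-hand side of
\eqref{balance} converges, while the left-hand side is lower semicontinuous.
\end{proof}

If the chain rule $M\bk=(b(x_1),\dots,b(x_N))$ were exact, the last integral in
\eqref{balance} would formally vanish by \eqref{limit2}. Near contact this identity must
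fail, so we cut off. Let
\[
 d:=N^{-9/10},\qquad \cC:=\big\{q\in Q:\ |x_i-x_j|<2d\ \text{ for some }i\ne j\big\}.
\]
Fix a smooth $\vartheta:\R\to[0,1]$ with $\vartheta=0$ on $(-\infty,1]$ and $\vartheta=1$
on $[2,\infty)$. We define
\[
 \chi:=\prod_{i<j}\vartheta\Big(\frac{|x_i-x_j|}d\Big),\qquad
 \bb:=\chi\,\big(b(x_1),\dots,b(x_N)\big),\qquad \cR:=|M\bk-\bb|_g^2 .
\]

\begin{prop}\label{prop:balance}
For all $t\le T$,
\begin{equation}\label{balance2}
 \cH(t)+c\int_0^tI\dd s\le\cH(0)+C\int_0^t\big(\E[\cR]+\Prob(\cC)\big)\dd s .
\end{equation}
\end{prop}

\begin{proof}
By Young's inequality,
$\xi\cdot M\bk\le\xi\cdot\bb+\frac\theta2|\xi|_M^2+\frac1{2\theta}\cR$. The field $\bb$ is
bounded, and $w_i=1$ for all $i$ on its support. So we may integrate by parts, and
\eqref{limit2} gives
\[
 \E[\xi\cdot\bb]=-\E\Big[\frac{\Div(G\bb)}G\Big]
 =\E\Big[\chi\,\partial_t\log G-\sum_ib(x_i)\cdot\nabla_i\chi\Big].
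\]
In the last sum, the pair $\{i,j\}$ contributes only if $|x_i-x_j|<2d$. Its contribution
is then at most $Cd^{-1}|b(x_i)-b(x_j)|\lesssim1$. On the support of $\chi$ all distances
are at least $d$, so there are at most $CN$ such pairs. Moreover, $\chi=1$ outside $\cC$
and $|\partial_t\log G|\lesssim N$. Therefore
$\E[\xi\cdot\bb-\partial_t\log G]\lesssim N\,\Prob(\cC)$. We insert this into
\eqref{balance} and divide by $N$. It remains to note that $N\theta=\tau$, and that
$\frac\theta N\E|\xi|^2_M\ge cI$ by \eqref{lower} and \eqref{scaling}.
\end{proof}

To estimate $\cR$ we need the Coulomb potentials and the Coulomb energy,
\[
 W_i(x):=\frac1N\sum_{j\ne i}\frac1{|x-x_j|},\qquad W:=\frac1N\sum_iW_i(x_i),
\]
and, with $\Phi_d:=\Phi\,\one_{\{|x|\ge d\}}$, the velocity fluctuations
\[
 Y_i(x):=\frac1N\sum_{j\ne i}\Phi_d(x-x_j)k(x_j)-u(x).
\]
Note that the functions $W_i$ and $Y_i$ do not depend on $x_i$.

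\begin{lem}\label{lem:chain}
We have
\begin{align}
 \cR&\lesssim1+W&&\text{on }Q,\label{crude}\\
 \cR&\lesssim\frac1N\sum_i\big(|Y_i(x_i)|^2+N^{-1/5}W_i(x_i)^2\big)
 &&\text{on }Q\setminus\cC.\label{fine}
\end{align}
\end{lem}

\begin{proof}
By \eqref{upper}, $|M\bk|_g^2=|\bk|_M^2\lesssim\frac1{NR}+W$. By \eqref{lower},
$|\bb|_g^2\lesssim NR$. This proves \eqref{crude}.

\smallskip

For \eqref{fine} we start from the superposition of single-sphere flows, as in \cite{RP},
\[
 \bar u:=\frac1N\sum_j(\Phi*\sigma_j)\,k(x_j).
\]
It satisfies $\int\nabla\bar u:\nabla v=\bk\cdot U(v)$ for all $v\in\cV_q$. By
\eqref{flow}, $u_\bk$ is thus the orthogonal projection of $\bar u$ onto $\cV_q$.
Consequently, for every $\tilde u\in\cV_q$ with $U(\tilde u)=\bb$,
\begin{equation}\label{proj}
 \cR\le\|\nabla(u_\bk-\tilde u)\|_{L^2}^2\le\|\nabla(\bar u-\tilde u)\|_{L^2}^2 .
\end{equation}
By Stokes' formula, $\Phi*\sigma_j$ equals $\frac1{6\pi R}\mathrm{Id}=\gamma N\,\mathrm{Id}$
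in $B_j$, and $(1+\frac{R^2}6\Delta)\Phi(\cdot-x_j)$ outside. Hence
$\bar u=b(x_i)+\delta u_i$ in $B_i$, where
\[
 \delta u_i:=\frac1N\sum_{j\ne i}(\Phi*\sigma_j)\,k(x_j)-u(x_i).
\]
For $q\notin\cC$, the field $\delta u_i$ is smooth and divergence free in $B(x_i,2R)$, and
there it satisfies
\[
 |\delta u_i-Y_i(x_i)|+R|\nabla\delta u_i|+R^2|\nabla^2\delta u_i|
 \lesssim\frac1N\sum_{j\ne i}\frac R{|x_i-x_j|^2}\le\frac Rd\,W_i(x_i).
\]
In this ball, $\delta u_i=\curl a_i$ with
$a_i(x):=\int_0^1s\,\delta u_i(x_i+s(x-x_i))\dd s\times(x-x_i)$. Let $\eta_i$ be a standard
cut-off function for $B_i$ in $B(x_i,2R)$. Then $\tilde u:=\bar u-\sum_i\curl(\eta_ia_i)$
is divergence free and equals $b(x_i)$ on $B_i$. The corrections have disjoint supports,
and so \eqref{proj} gives
\[
 \cR\lesssim R\sum_i\Big(|Y_i(x_i)|^2+\frac{R^2}{d^2}W_i(x_i)^2\Big).
\]
This is \eqref{fine}, since $R\lesssim N^{-1}$ and $R^2/d^2\lesssim N^{-1/5}$.
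\end{proof}

\section{Control of clusters}\label{sec:clusters}

This section does not use the dynamics. The time is fixed, and $F$ is any probability
density on $Q$ with $\sqrt F\in H^1_{\rm loc}(Q)$ and $I<\infty$. Our aim is to bound the
contribution of $\cC$ to $\E[W]$.

\medskip

We call $z(x):=x\cdot e_3$ the height of $x$; this choice of direction is unrelated to the
force. Let $\ell:=200R$, so that $\ell\le d$ for large $N$. A \emph{pair} is a set of two
points at distance less than $\ell$. A \emph{triple} is a set of three points whose mutual
distances are all less than $\ell$. We begin with an inequality for one particle moving
among frozen ones.

\begin{lem}\label{lem:one}
Let $\omega\subset\R^3$ be a finite set and $s\in[-\infty,\infty)$. Assume that
$\omega\cap\{z>s\}$ contains no triple. Put
\[
 \cO:=\{\dist(\cdot,\omega)>2R\},\qquad
 w:=\min\Big\{1,\frac{\dist(\cdot,\omega)}R-2\Big\},
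\]
and let $\psi\in H^1_{\rm loc}(\cO)$ satisfy
$\cN:=\int_\cO(\psi^2+w|\nabla\psi|^2)<\infty$. Then the following holds with a universal
constant $C$.
\begin{itemize}
\item[(i)] There is $\tilde\psi\in H^1(\R^3)$ with $\|\tilde\psi\|_{H^1}^2\le C\cN$ that
coincides with $\psi$ on the set
\[
 \cO_s:=\{z>s+20R\}\cap\{\dist(\cdot,\omega)\ge20R\}.
\]
\item[(ii)] Let $A$ be the set of all $x\in\cO$ with $z(x)\ge s$ such that no point of
$\omega\cap B(x,\ell/2)$ is higher than $x$. For a Borel function $Z\ge0$, let
$Z^*(x):=\sup_{B(x,\ell)}Z$. Then
\[
 \int_AZ\psi^2\le C\|Z^*\|_{L^{3/2}}\,\cN .
\]
\end{itemize}
\end{lem}

\begin{proof}
(i) Join two points of $\omega\cap\{z>s\}$ if their distance is less than $10R$. As there
is no triple, each connected component has one or two points. A component with two points
is at distance at least $\ell-10R$ from the rest of $\omega\cap\{z>s\}$. With a single
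point $x$ we associate the hole $B(x,3R)$ and the larger ball $B(x,4R)$. With two points
with midpoint $m$ we associate the hole $B(m,8R)$ and the larger ball $B(m,9R)$. The larger
balls are pairwise disjoint. The holes do not meet $\cO_s$, and they cover the
$3R$-neighborhood of $\omega\cap\{z>s\}$.

Consider the half-space $P:=\{z>s+20R\}$. If a hole meets $P$, its larger ball lies in
$\{z>s+3R\}$. Hence $w=1$ on the shell between this hole and its larger ball, and also on
$P$ minus all holes. We extend $\psi$ from each of these shells into its hole by the usual
procedure \cite{CSJP}: subtract the mean over the shell, reflect, cut off, and add the mean
back. By Poincar\'e's inequality and scaling, this bounds $\int\psi^2$ and
$\int|\nabla\psi|^2$ over the hole by the respective integrals over the shell. We obtain a
function in $H^1(P)$, which we reflect across $\partial P$ if $s>-\infty$.

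\smallskip

(ii) Let $x\in A$ and $0<t\le30R$. The points of $\omega\cap B(x,\ell/2)$ are not higher
than $x$, so their distance to $x+te_3$ is at least $(4R^2+t^2)^{1/2}$. All other points of
$\omega$ are at distance at least $70R$ from $x+te_3$. Therefore
\begin{equation}\label{escape}
 w(x+te_3)\ge\frac{t^2}{CR^2}\quad\text{for }0<t\le30R,\qquad
 x+te_3\in\cO_s\quad\text{for }20R<t\le30R .
\end{equation}
By continuity, \eqref{escape} also holds for $x\in\overline A$. If $\phi(30R)=0$, an
integration by parts gives Hardy's inequality
$\int_0^{30R}\phi^2\le4\int_0^{30R}t^2(\phi')^2$. We apply it to $\psi(x+te_3)$ multiplied
by a cut-off function that equals one for $t\le20R$. On almost every vertical line and for
all $x\in\overline A$ on that line, we obtain
\begin{equation}\label{hardy}
 \int_0^R\psi^2(x+te_3)\dd t\le CR^2\int_0^{30R}(w|\nabla\psi|^2)(x+te_3)\dd t
 +C\int_{20R}^{30R}\tilde\psi^2(x+te_3)\dd t .
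\end{equation}
Divide the line into intervals $J$ of length $R$. For each $J$ that meets $A$, use
\eqref{hardy} with $x$ the infimum of $A\cap J$, and multiply by $\sup_JZ$. This factor is
at most $Z^*(x+te_3)$ for $0\le t\le30R$. The segments involved have bounded overlap.
Summing over $J$ and integrating over the lines, we find
\[
 \int_AZ\psi^2\le CR^2(\sup Z)\,\cN+C\int Z^*\tilde\psi^2 .
\]
Since $R^2\sup Z\le C\|Z^*\|_{L^{3/2}}$, the claim follows from (i) and the inequalities of
H\"older and Sobolev.
\end{proof}

For $q\in Q$ we let $\omega:=\{x_1,\dots,x_N\}$ and $\omega_i:=\omega\setminus\{x_i\}$. We
apply Lemma~\ref{lem:one} with the frozen set $\omega_i$ to $\psi=\sqrt F$, viewed as a
function of $x_i$. Then $w=w_i$, and
\begin{equation}\label{norm}
 \psi^2+w|\nabla\psi|^2\lesssim F\,(1+w_i|\xi_i|^2),
\end{equation}
because $\nabla\log\rho$ is bounded. The first application concerns separated
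configurations. Let $\cX$ be the Banach space $L^{3,\infty}(\R^3)+L^4(\R^3)$, where the
weak space $L^{3,\infty}$ is equipped with a norm equivalent to its usual quasi-norm.

\begin{cor}\label{cor:sep}
Let $Z_i\in\cX$ depend measurably on $\omega_i$, and not on $x_i$. Then
\[
 \E\big[\one_{Q\setminus\cC}\,|Z_i(x_i)|^2\big]
 \lesssim\E\big[\|Z_i\|_\cX^2\,(1+w_i|\xi_i|^2)\big].
\]
\end{cor}

\begin{proof}
If $q\notin\cC$, then $\omega_i$ contains no triple and $x_i\in\cO_{-\infty}$. The space
$H^1(\R^3)$ embeds into $L^4$ and into the Lorentz space $L^{6,2}$, see \cite{Peetre}. So
H\"older's inequality gives
$\int|Z_i|^2\tilde\psi^2\le C\|Z_i\|_\cX^2\|\tilde\psi\|_{H^1}^2$. We use
Lemma~\ref{lem:one}\,(i) and \eqref{norm}, and integrate over the other particles.
\end{proof}

We now turn to $\cC$. The hard-core constraint implies that a ball of radius $r\ge R$
contains at most $C(r/R)^3$ centers. Hence
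\begin{equation}\label{packing}
 W\lesssim\frac1N\cdot\frac{N^{2/3}}R\lesssim N^{2/3}\qquad\text{on }Q .
\end{equation}
So we may discard an event whose probability is much smaller than $N^{-2/3}(1+I)$. The next
definition provides such an event. We may assume that all heights are distinct, as this
holds almost surely.

\begin{defn}
A finite set is \emph{tame} if it contains no triple and at most $N^{2/5}$ pairs. For a
finite set $\omega$, let $\omega^\circ$ consist of its $m$ highest points, where $m$ is the
largest number for which these form a tame set. If $\omega$ is not tame, let $\omega^+$ be
$\omega^\circ$ together with the next highest point, and let $s(\omega)$ be the height of
that point. If $\omega$ is tame, let $\omega^+:=\omega$ and $s(\omega):=-\infty$. A point
$x\in\omega^\circ$ is \emph{exposed} if no point of $\omega\cap B(x,\ell/2)$ is higher
than $x$.
\end{defn}

\begin{prop}\label{prop:cluster}
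We have
\[
 \E\big[\one_\cC\,(1+W)\big]\lesssim N^{-1/15}(1+I).
\]
\end{prop}

\begin{proof}
\emph{Step 1. An inequality for exposed particles.} Subsets of tame sets are tame. If
$x_j\in\omega^\circ$, then $\omega^\circ\setminus\{x_j\}$ is therefore a tame set of
highest points of $\omega_j$. It follows that
\begin{equation}\label{mono}
 \omega^+\setminus\{x_j\}\subset\omega_j^+\qquad\text{and}\qquad
 s(\omega_j)\le s(\omega)<z(x_j).
\end{equation}
The set $\omega_j\cap\{z>s(\omega_j)\}=\omega_j^\circ$ contains no triple, so
Lemma~\ref{lem:one} applies to $\omega_j$ with $s=s(\omega_j)$. By \eqref{mono}, an exposed
point $x_j$ belongs to the corresponding set $A$. Let $Z_j\ge0$ be functions on $\R^3$ that
depend measurably on $\omega_j$, and not on $x_j$. Then Lemma~\ref{lem:one}\,(ii) and
\eqref{norm} give
\begin{equation}\label{exposed}
 \E\Big[\sum_{j:\ x_j\text{ exposed}}Z_j(x_j)\Big]
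 \lesssim N(1+I)\,\sup_{j,\,\omega_j}\|Z_j^*\|_{L^{3/2}} .
\end{equation}

\emph{Step 2. There are many exposed particles.} To each $x\in\omega^\circ$ we assign an
exposed point $\hat x$ with $z(\hat x)\ge z(x)$ and $|\hat x-x|<\ell/2$. If $x$ is exposed,
we take $\hat x=x$. Otherwise, we take for $\hat x$ a higher point of
$\omega\cap B(x,\ell/2)$. It lies in $\omega^\circ$. It is exposed, since a still higher
point within $\ell/2$ of it would complete a triple in $\omega^\circ$. The absence of
triples also shows that the map $x\mapsto\hat x$ is at most two-to-one.

\smallskip

\emph{Step 3. Configurations that are not tame.} We claim that
\begin{equation}\label{wild}
 \Prob(\omega\text{ is not tame})\lesssim N^{-11/15}(1+I).
\end{equation}
If $\omega$ is not tame, then neither is $\omega^+$. There are two cases.

Suppose that $\omega^+$ contains a triple, and let $x$ be the highest point of that triple.
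Then $x\in\omega^\circ$, and we write $\hat x=x_j$. By \eqref{mono}, the two lower points of
the triple form a pair in $\omega_j^+$, and they are within $2\ell$ of $x_j$. Let $Z_j$ be
the indicator function of the $2\ell$-neighborhood of the union of all pairs in
$\omega_j^+$. The set $\omega_j^\circ$ contains at most $N^{2/5}$ pairs. By the hard-core
constraint, the additional point of $\omega_j^+$ belongs to a bounded number of pairs. Thus
$\|Z_j^*\|_{L^{3/2}}\lesssim(N^{2/5}\ell^3)^{2/3}\lesssim N^{-26/15}$. By \eqref{exposed},
this case has probability $\lesssim N^{-11/15}(1+I)$.

Suppose that $\omega^+$ contains more than $N^{2/5}$ pairs. The upper point of each of them
lies in $\omega^\circ$, and each point belongs to a bounded number of pairs. By Step 2, at
least $cN^{2/5}$ exposed points $x_j$ are within $2\ell$ of $\omega_j$. Let $Z_j$ be the
indicator function of the $2\ell$-neighborhood of $\omega_j$, for which
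$\|Z_j^*\|_{L^{3/2}}\lesssim(N\ell^3)^{2/3}\lesssim N^{-4/3}$. By \eqref{exposed}, this case
has probability $\lesssim N^{-2/5}N^{-1/3}(1+I)$. This proves \eqref{wild}.

\smallskip

\emph{Step 4. Tame configurations.} Now $\omega^\circ=\omega$. If $q\in\cC$, then by Step 2
some exposed point $x_j$ is within $3d$ of $\omega_j$. Taking for $Z_j$ the indicator
function of the $3d$-neighborhood of $\omega_j$, we get
\begin{equation}\label{tame1}
 \Prob(q\in\cC,\ \omega\text{ is tame})\lesssim N(Nd^3)^{2/3}(1+I)=N^{-2/15}(1+I).
\end{equation}
Next let $\delta:=N^{-1/15}$. We have $W\le\delta^{-1}+W^\delta$, where $W^\delta$ is the
part of the double sum $W$ that comes from distances less than $\delta$. If
$x,y\in\omega$ and $x$ is higher than $y$, then $\hat x\ne y$ and
$|\hat x-y|\le|x-y|+\ell/2\le51|x-y|$. Consequently,
\[
 W^\delta\lesssim\frac1N\sum_{j:\ x_j\text{ exposed}}Z_j(x_j),\qquad
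 Z_j(x):=\frac1N\sum_{i\ne j}\frac{\one_{\{|x-x_i|<2\delta\}}}{\max\{|x-x_i|,R\}} .
\]
Since $Z_j^*(x)\lesssim\frac1N\sum_{i\ne j}|x-x_i|^{-1}\one_{\{|x-x_i|<3\delta\}}$, we have
$\|Z_j^*\|_{L^{3/2}}\lesssim\delta$. So \eqref{exposed} yields
\begin{equation}\label{tame2}
 \E\big[\one_{\{\omega\text{ is tame}\}}W^\delta\big]\lesssim\delta\,(1+I).
\end{equation}
Combining \eqref{packing}, \eqref{wild}, \eqref{tame1} and \eqref{tame2}, we conclude that
\[
 \E[\one_\cC(1+W)]\lesssim\big(N^{2/3}N^{-11/15}+\delta^{-1}N^{-2/15}+\delta\big)(1+I)
 =3N^{-1/15}(1+I).\qedhere
\]
\end{proof}

\section{The mean-field limit}\label{sec:mf}

It remains to relate the velocity fluctuations to the relative entropy. Let
\[
 y(q):=\Big\|\frac1N\sum_j\Phi_d(\cdot-x_j)k(x_j)-u\Big\|_\cX .
\]
Since $|x|^{-1}\in L^{3,\infty}$, each term of the sum has norm $\lesssim N^{-1}$. For the
same reason,
\begin{equation}\label{leave}
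 \big|\,\|Y_i\|_\cX-y\,\big|\lesssim N^{-1}\qquad\text{and}\qquad\|W_i\|_\cX\lesssim1 .
\end{equation}

\begin{lem}\label{lem:conc}
We have $\E[y^2]\lesssim\cH+N^{-1/2}$.
\end{lem}

\begin{proof}
Under $G$, the points $x_j$ are independent with density $\rho$. By \eqref{limit2}, the
function inside the norm has mean $(\Phi_d-\Phi)*(\rho k)$, whose $L^3$ norm is
$\lesssim d^2$. To bound the centered part, we split $\Phi_d$ at $|x|=1$. The inner piece
has $L^3$ norm $\lesssim\log N$, and the outer piece has $L^4$ norm $\lesssim1$. For
$2\le p<\infty$, independent centered $L^p$-valued random variables satisfy
$\E\|\sum_jX_j\|_{L^p}^2\le C_p\sum_j\E\|X_j\|_{L^p}^2$, see \cite[Chapter 9]{LT}. Hence
$\bar y:=\int y\,G\lesssim N^{-1/2}\log N$.

Changing one point changes $y$ by at most $C/N$. By the bounded differences inequality
\cite{McD}, the event $\{y\ge\bar y+r\}$ has $G$-probability at most $e^{-cNr^2}$. So
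$\int\exp(cN(y-\bar y)_+^2)\,G\le2$ with a smaller $c$. The entropy inequality
$\E[X]\le H(F|G)+\log\int e^XG$ now gives $\E[(y-\bar y)_+^2]\lesssim\cH+N^{-1}$.
\end{proof}

We can now prove the main result of the paper.

\begin{thm}\label{thm:main}
Let $\gamma,\tau,T>0$, let $f$ and $\rho_0$ satisfy Assumption~\ref{ass}, and let $\rho$ be
the solution of \eqref{limit}. There are constants $C$ and $N_0$, depending only on these
data, with the following property. Let $N\ge N_0$, and let $F_t$ be the law of the solution
of \eqref{sde} in the scaling \eqref{scaling}, started from any probability density $F_0$
on $Q$. Then
\[
 \sup_{0\le t\le T}\frac1NH\big(F_t\,|\,\rho_t^{\otimes N}\big)
 \le C\Big(\frac1NH\big(F_0\,|\,\rho_0^{\otimes N}\big)+N^{-1/15}\Big).
\]
\end{thm}

\begin{proof}
We may assume that $\cH(0)<\infty$. By Lemma~\ref{lem:balance} and \eqref{lower}, $\cH$ is
bounded and $I$ is integrable on $[0,T]$. Let $\eps\in(0,1)$, to be fixed below. The
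implicit constants in this proof do not depend on $\eps$. We take $N$ so large that
$|\,\|Y_i\|_\cX-y\,|\le\eps/4$, see \eqref{leave}. To estimate $\E[\cR]$, we split $Q$ into
\[
 \cC,\qquad Q':=\{q\notin\cC:\ y\le\eps\},\qquad Q'':=\{q\notin\cC:\ y>\eps\}.
\]
On $\cC$, the bound \eqref{crude} and Proposition~\ref{prop:cluster} give
\begin{equation}\label{part1}
 \E[\one_\cC\cR]+\Prob(\cC)\lesssim N^{-1/15}(1+I).
\end{equation}
On $Q'$ we use \eqref{fine}. We apply Corollary~\ref{cor:sep} to
$Z_i=Y_i\one_{\{\|Y_i\|_\cX\le2\eps\}}$ and to $Z_i=W_i$. Together with \eqref{leave}, this
yields
\begin{equation}\label{part2}
 \E[\one_{Q'}\cR]\lesssim\eps^2I+\E[y^2]+N^{-1/5}(1+I).
\end{equation}
On $Q''$ we use \eqref{crude} in the form
$\cR\lesssim\eps^{-2}+\frac{\eps^2}N\sum_iW_i(x_i)^2$. We apply Corollary~\ref{cor:sep} to
$Z_i=W_i\one_{\{\|Y_i\|_\cX>\eps/2\}}$. The indicator equals one on $Q''$, and it vanishes
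if $y\le\eps/4$. Hence
\begin{equation}\label{part3}
 \E[\one_{Q''}\cR]\lesssim\eps^2I+\eps^{-2}\,\Prob(y>\eps/4)
 \lesssim\eps^2I+\eps^{-4}\,\E[y^2].
\end{equation}
Adding \eqref{part1}--\eqref{part3} and using Lemma~\ref{lem:conc}, we obtain
\[
 \E[\cR]+\Prob(\cC)\lesssim\big(\eps^2+N^{-1/15}\big)I+\eps^{-4}\big(\cH+N^{-1/15}\big)
\]
for almost every time. We fix $\eps$ small and then $N_0$ large, so that the term containing
$I$ is absorbed by the left-hand side of \eqref{balance2}. This leaves
\[
 \cH(t)\le\cH(0)+C\int_0^t\big(\cH+N^{-1/15}\big)\dd s ,
\]
and Gronwall's inequality completes the proof.
\end{proof}

As a consequence, we obtain propagation of chaos in total variation.

\begin{cor}\label{cor:chaos}
In the setting of Theorem~\ref{thm:main}, let $F_0$ be the measure $\rho_0^{\otimes N}$
conditioned on $Q$. For $m\le N$, let $F_t^{(m)}$ be the law of the first $m$ particles at
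time $t$. Then
\[
 \sup_{0\le t\le T}\big\|F_t^{(m)}-\rho_t^{\otimes m}\big\|_{L^1}\le C\sqrt m\,N^{-1/30}.
\]
\end{cor}

\begin{proof}
Since $\rho_0$ is bounded, the complement of $Q$ has $G_0$-probability
$\lesssim N^2R^3\lesssim N^{-1}$. Hence $H(F_0|G_0)=-\log\int_QG_0\lesssim N^{-1}$. The law
$F_t$ is symmetric in the particles, so superadditivity of the relative entropy gives
$H(F_t^{(m)}|\rho_t^{\otimes m})\le\frac{2m}NH(F_t|G_t)$. The claim follows from
Theorem~\ref{thm:main} and Pinsker's inequality.
\end{proof}

\appendix

\section{A comparison field for nearly touching spheres}\label{app:field}

We construct the field $v_i$ used in Lemma~\ref{lem:mob}. The method, cutting off a vector
potential across the gaps, is the usual one in lubrication estimates (cf.\ \cite{HT}). By
scaling and translation we may take $R=1$ and $x_i=0$. All constants below are universal.

\medskip

Let $K:=\{j\ne i:|x_j|<3\}$ and $p_j:=x_j/|x_j|$. For distinct $j,m\in K$ we have
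\[
 4<|x_j-x_m|^2=(|x_j|-|x_m|)^2+|x_j||x_m||p_j-p_m|^2\le1+9|p_j-p_m|^2 .
\]
So the points $p_j$ are uniformly separated, and their number is bounded. We can therefore
choose $\varphi$ with $\nabla\varphi(p_j)=\frac12U_i\times p_j$ for all $j\in K$ and
$\|\varphi\|_{C^3}\le C|U_i|$. The potential $a:=\frac12U_i\times x-\nabla\varphi$ satisfies
$\curl a=U_i$. On $B(0,2)$, it also satisfies
\begin{equation}\label{pot}
 |a|+|\nabla a|+|\nabla^2a|\le C|U_i|,\qquad |a(x)|\le C|U_i|\,|x-p_j|\quad(j\in K).
\end{equation}
Let $r_0(x):=|x|-1$, $r_j(x):=|x-x_j|-1$ and $\delta_j:=r_0+r_j\ge h_{ij}$. Take a smooth
$\eta$ with $\eta=1$ on $(-\infty,\frac13]$ and $\eta=0$ on $[\frac23,\infty)$, and set
\[
 v_i:=\curl\Big(a\,\eta(r_0)\prod_{j\in K}\eta\Big(\frac{r_0}{\delta_j}\Big)\Big).
\]
This field is smooth, divergence free and supported in $B(0,2)$. It equals $U_i$ on $B_i$.
It vanishes on $B_j$, since there $r_0/\delta_j\ge1$ if $j\in K$, and $r_0\ge1$ otherwise.

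\medskip

Within $B(0,2)$, the derivatives of the $j$-th factor are supported in
$\Lambda_j:=\{\frac13\le r_0/\delta_j\le\frac23\}$. On this set, those of order $n\le2$ are
bounded by $C\delta_j^{-n}$, and $0\le r_0,r_j\le\delta_j\le C$. Moreover,
$|x_j|-|x|=1+h_{ij}-r_0$ implies
\[
 |x||x_j|\,\Big|\frac x{|x|}-p_j\Big|^2=(1+r_j)^2-(1+h_{ij}-r_0)^2\le C\delta_j
 \qquad\text{on }\Lambda_j .
\]
This has two consequences. First, $|a|\le C|U_i|\delta_j^{1/2}$ on $\Lambda_j$ by
\eqref{pot}, and hence
\[
 |\nabla v_i|\le C|U_i|\Big(1+\sum_{j\in K}\one_{\Lambda_j}\delta_j^{-3/2}\Big).
\]
Second, the set $\Lambda_j\cap\{\delta_j\le t\}$ has volume at most $Ct^2$. Summing over
dyadic $t\ge h_{ij}$, we find $\int_{\Lambda_j}\delta_j^{-3}\le C/h_{ij}$. Thus
$\int|\nabla v_i|^2\le C|U_i|^2/w_i$.

\section{Regularity of the limit equation}\label{app:pde}

\begin{lem}
Under Assumption~\ref{ass}, the system \eqref{limit} with $u=\Phi*(\rho f)$ has a unique
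global smooth solution such that each $\rho_t$ is a positive probability density and
$|\nabla^m\rho|\le C_{m,T}\,\rho$ on $[0,T]\times\R^3$ for all $m$ and $T$. This solution is
bounded on $[0,T]\times\R^3$.
\end{lem}

\begin{proof}
A probability density with Lipschitz logarithm is bounded, so $\rho_0\in L^1\cap L^\infty$.
Let $u$ be a given divergence-free field with bounded spatial derivatives of all orders. The
first equation in \eqref{limit} then preserves mass, and its solution is
\[
 \rho(t,x)=\E\Big[\rho_0(X_t^x)\exp\Big(-\gamma\int_0^t\Div f(X_s^x)\dd s\Big)\Big],
\]
where $\mathrm dX^x_s=-(u+\gamma f)(t-s,X^x_s)\dd s+\sqrt{2\gamma\tau}\dd\beta_s$ and
$X_0^x=x$. Hence $\rho$ is positive, and it is bounded independently of $u$. As the noise is
additive, the derivatives of $X^x_s$ in $x$ up to order $m$ obey deterministic bounds in
terms of $\sup_t\|u\|_{C^m}$. Differentiating the formula and using
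$|\nabla^n\rho_0|\le C_n\rho_0$, we get $|\nabla^m\rho|\le C\rho$, with $C$ depending on $u$
only through this norm. Conversely, since $\Phi,\nabla\Phi\in L^1+L^\infty$,
\[
 \|\Phi*(\rho f)\|_{C^{m+1}}\le C\sum_{n\le m}\|\nabla^n\rho\|_{L^1\cap L^\infty}.
\]
We iterate the map $u\mapsto\rho\mapsto\Phi*(\rho f)$, starting from $u=0$. By induction on
$m$, all these bounds hold uniformly along the iteration. The difference of two consecutive
densities solves the linear equation with the source
$-(u^{n+1}-u^n)\cdot\nabla\rho^n$. Therefore
\[
 \|\rho^{n+1}_t-\rho^n_t\|_{L^1\cap L^\infty}
 \le C\int_0^t\|\rho^n_s-\rho^{n-1}_s\|_{L^1\cap L^\infty}\dd s .
\]
So the iteration converges on $[0,T]$, and the limit inherits the bounds. The same estimate
gives uniqueness.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Batchelor} G.~K. Batchelor. Brownian diffusion of particles with hydrodynamic
interaction. \emph{J. Fluid Mech.}, 74:1--29, 1976.

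\bibitem{BF} F.~Bernis and A.~Friedman. Higher order nonlinear degenerate parabolic
equations. \emph{J. Differential Equations}, 83:179--206, 1990.

\bibitem{BB} J.~F. Brady and G.~Bossis. Stokesian dynamics. \emph{Annu. Rev. Fluid Mech.},
20:111--157, 1988.

\bibitem{CSJP} D.~Cioranescu and J.~Saint Jean Paulin. Homogenization in open sets with
holes. \emph{J. Math. Anal. Appl.}, 71:590--607, 1979.

\bibitem{DLM} P.~Diaconis, G.~Lebeau, and L.~Michel. Geometric analysis for the Metropolis
algorithm on Lipschitz domains. \emph{Invent. Math.}, 185:239--281, 2011.

\bibitem{Duerinckx} M.~Duerinckx. Semi-dilute rheology of particle suspensions: derivation
of Doi-type models. Preprint, 2023.

\bibitem{EM} D.~L. Ermak and J.~A. McCammon. Brownian dynamics with hydrodynamic
interactions. \emph{J. Chem. Phys.}, 69:1352--1360, 1978.

\bibitem{FHM} N.~Fournier, M.~Hauray, and S.~Mischler. Propagation of chaos for the 2D
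viscous vortex model. \emph{J. Eur. Math. Soc.}, 16:1423--1466, 2014.

\bibitem{FOT} M.~Fukushima, Y.~Oshima, and M.~Takeda. \emph{Dirichlet Forms and Symmetric
Markov Processes}. De Gruyter, second edition, 2011.

\bibitem{GGKO} B.~Gess, R.~S. Gvalani, F.~Kunick, and F.~Otto. Thermodynamically consistent
and positivity-preserving discretization of the thin-film equation with thermal noise.
arXiv:2109.06083, 2021.

\bibitem{GOS} B.~Gess, F.~Otto, and M.~Sauerbrey. Dirichlet form approach to stochastic
thin-film equations. arXiv:2610.42086, 2026.

\bibitem{GH} C.~Grandmont and M.~Hillairet. Existence of global strong solutions to a
beam--fluid interaction system. \emph{Arch. Ration. Mech. Anal.}, 220:1283--1333, 2016.

\bibitem{GR} G.~Gr\"un and M.~Rumpf. Nonnegativity preserving convergent schemes for the
thin film equation. \emph{Numer. Math.}, 87:113--152, 2000.

\bibitem{Hillairet} M.~Hillairet. Lack of collision between solid bodies in a 2D
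incompressible viscous flow. \emph{Comm. Partial Differential Equations}, 32:1345--1371,
2007.

\bibitem{HSa} M.~Hillairet and L.~Sabbagh. Global solutions to coupled (Navier--)Stokes
Newton systems in $\R^3$. \emph{Asymptot. Anal.}, 2023.

\bibitem{HT} M.~Hillairet and T.~Takahashi. Collisions in three-dimensional fluid structure
interaction problems. \emph{SIAM J. Math. Anal.}, 40:2451--2477, 2009.

\bibitem{Hoefer} R.~M. H\"ofer. Sedimentation of inertialess particles in Stokes flows.
\emph{Comm. Math. Phys.}, 360:55--101, 2018.

\bibitem{HLM} R.~M. H\"ofer, M.~Leocata, and A.~Mecherbet. Derivation of the viscoelastic
stress in Stokes flows induced by non-spherical Brownian rigid particles through
homogenization. Preprint, 2022.

\bibitem{HS} R.~M. H\"ofer and R.~Schubert. The influence of Einstein's effective viscosity
on sedimentation at very small particle volume fraction. \emph{Ann. Inst. H. Poincar\'e C
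Anal. Non Lin\'eaire}, 38:1897--1927, 2021.

\bibitem{JO} P.-E. Jabin and F.~Otto. Identification of the dilute regime in particle
sedimentation. \emph{Comm. Math. Phys.}, 250:415--432, 2004.

\bibitem{JW} P.-E. Jabin and Z.~Wang. Quantitative estimates of propagation of chaos for
stochastic systems with $W^{-1,\infty}$ kernels. \emph{Invent. Math.}, 214:523--591, 2018.

\bibitem{LT} M.~Ledoux and M.~Talagrand. \emph{Probability in Banach Spaces}. Springer,
1991.

\bibitem{Liu} Y.~Liu. Global strong solutions without contact for a viscous fluid
interacting with a purely elastic beam. arXiv:2610.22090, 2026.

\bibitem{McD} C.~McDiarmid. On the method of bounded differences. In \emph{Surveys in
Combinatorics}, pages 148--188. Cambridge University Press, 1989.

\bibitem{Mecherbet} A.~Mecherbet. Sedimentation of particles in Stokes flow. \emph{Kinet.
Relat. Models}, 12:995--1044, 2019.

\bibitem{Peetre} J.~Peetre. Espaces d'interpolation et th\'eor\`eme de Soboleff. \emph{Ann.
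Inst. Fourier}, 16:279--317, 1966.

\bibitem{RL} M.~Rex and H.~L\"owen. Dynamical density functional theory with hydrodynamic
interactions and colloids in unstable traps. \emph{Phys. Rev. Lett.}, 101:148302, 2008.

\bibitem{RP} J.~Rotne and S.~Prager. Variational treatment of hydrodynamic interaction in
polymers. \emph{J. Chem. Phys.}, 50:4831--4837, 1969.

\bibitem{ST} Y.~Saisho and H.~Tanaka. Stochastic differential equations for mutually
reflecting Brownian balls. \emph{Osaka J. Math.}, 23:725--740, 1986.

\bibitem{Starovoitov} V.~N. Starovoitov. Behavior of a rigid body in an incompressible
viscous fluid near a boundary. In \emph{Free Boundary Problems (Trento, 2002)}, pages
313--327. Birkh\"auser, 2004.

\bibitem{Yau} H.-T. Yau. Relative entropy and hydrodynamics of Ginzburg--Landau models.
\emph{Lett. Math. Phys.}, 22:63--80, 1991.

\end{thebibliography}
\end{document}
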